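\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ii}{\mathbf{i}}
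\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Spec}{Spec}

\title[Grassmannians over the sphere spectrum]
{Derived categories of Grassmannians and flag varieties over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Efimov described the derived category of $\Gr(k,n)$ over $\Z$ by two dual semi-orthogonal decompositions and by a tilting bundle with quasi-hereditary endomorphism algebra. We show that the Grassmannian, together with this description, is defined over the sphere spectrum, and hence over every commutative ring spectrum.

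The structure sheaf which we construct is a sheaf of $\E_2$-rings. This is optimal: for $2\leq k\leq n-2$ there is no flat sheaf of $\E_3$-rings lifting the usual one.

For the flag varieties of an arbitrary split semisimple group we construct a sheaf of $\E_1$-rings and a full exceptional collection over the sphere. The main step identifies the integral Cox ring of a flag variety with the Borel--Moore homology of a monoid of rational maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Semi-orthogonal decompositions and tilting objects survive extension of scalars, so a theorem about them gets stronger as the base gets smaller. The derived category of a Grassmannian was described in characteristic zero by Kapranov \cite{Kap}, over all fields by Buchweitz, Leuschke and Van den Bergh \cite{BLVdB}, and over $\Z$ by Efimov \cite{Ef}. Among ordinary rings one cannot go further. However, $\Z$ is an algebra over the sphere spectrum $\bS$, and ring spectra such as $KU$ or $MU$ are not $\Z$-algebras. The aim of this paper is to replace $\Z$ by $\bS$.

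The first difficulty is to construct the Grassmannian itself.

\begin{defi}
Let $X$ be a scheme flat over $\Z$. An $\E_m$-form $X_{\bS}$ of $X$ is a Zariski sheaf $\widetilde\cO$ of $\E_m$-ring spectra on $X$, with an isomorphism $\pi_0\widetilde\cO\cong\cO_X$, such that $\pi_*\widetilde\cO(\Omega)=\cO_X(\Omega)\otimes\pi_*\bS$ for all affine open $\Omega\subset X$.
\end{defi}

Perfect $\widetilde\cO$-modules form a stable $\infty$-category $\Perf(X_{\bS})$, which is monoidal if $m\geq2$. We write $\Hom$ for its mapping spectra. There is a functor $E\mapsto E_{\Z}=E\otimes\Z$ to $\Perf(X)$, and we call $E$ a \emph{lift} of $E_{\Z}$. An object $E$ is \emph{exceptional} if $\bS\to\Hom(E,E)$ is an equivalence. A spectrum is called \emph{free} if it is a finite direct sum of unshifted copies of $\bS$.

Let $0<k<n$, and let $\cF$ and $\cQ$ be the tautological subbundle and quotient bundle on $\Gr(k,n)$. We follow the notation of \cite{Ef}. Thus $\cP(a,b)$ is the set of partitions with at most $b$ parts, all at most $a$; $S_\lambda$ and $W_\lambda$ are the Schur and Weyl functors; and $\Rep(\Z,GL_k)^d_{[0,a]}$ consists of the $\Z$-free representations of degree $d$ whose weights have all coordinates in $[0,a]$. Put
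\begin{equation}\label{eq:tilting}
\cE_d=\bigoplus_{\lambda\in\cP(k,n-k),\ |\lambda|=d}\ \bigotimes_i\Lambda^{\lambda_i}\cF,
\qquad \cE=\bigoplus_{d=0}^{k(n-k)}\cE_d.
\end{equation}

\begin{theo}[{\cite[Theorems 1.4--1.8 and their proofs]{Ef}}]\label{th:efimov}
Let $X=\Gr(k,n)$ over $\Z$.

1) The thick subcategories generated by $\cE_{k(n-k)},\dots,\cE_0$ form a semi-orthogonal decomposition of $\Perf(X)$. The one generated by $\cE_d$ is $D^b(\Rep(\Z,GL_k)^d_{[0,n-k]})$, and it is also generated by the $S_\lambda\cF$ with $\lambda\in\cP(n-k,k)$, $|\lambda|=d$.

2) The right dual decomposition has components $D^b(\Rep(\Z,GL_{n-k})^d_{[0,k]})$, generated by the $S_\mu\cQ$ with $\mu\in\cP(k,n-k)$, $|\mu|=d$.

3) For $\lambda$ and $\mu$ in these sets, $\{S_\lambda\cF\}$ and $\{W_\lambda\cF\}$ are full exceptional collections, with right duals $\{S_\mu\cQ[-|\mu|]\}$ and $\{W_\mu\cQ[-|\mu|]\}$.

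4) The bundle $\cE$ is tilting, and $\cB(k,n)=\End(\cE)$ carries two split quasi-hereditary structures.
\end{theo}

By a \emph{flag scheme} we mean $\bG/\mathbf P$, where $\bG$ is a split simply connected semisimple group over $\Z$ and $\mathbf P$ is a parabolic subgroup. Our first result constructs forms of flag schemes, and determines how commutative they can be in type $A$.

\begin{theo}\label{th:forms}
1) Every flag scheme has an $\E_1$-form.

2) Every flag scheme of $SL_n$ has an $\E_2$-form.

3) If a flag scheme $X$ has an $\E_3$-form, then $X\otimes\overline\F_2$ is a product of projective spaces.

In particular, for $2\leq k\leq n-2$ the Grassmannian $\Gr(k,n)$ has an $\E_m$-form if and only if $m\leq2$.
\end{theo}

For the forms which we construct, all mapping spectra in $\Perf(X_{\bS})$ are finite, and $\Perf(X_{\bS})\otimes\Z\simeq\Perf(X)$. Our main result is that all of Theorem \ref{th:efimov} holds over $\bS$.

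\begin{theo}\label{th:main}
Let $X_{\bS}$ be the $\E_2$-form of $\Gr(k,n)$ constructed below. Each $\Lambda^j\cF$ has a lift, unique up to isomorphism. Define $\widetilde\cE_d$ and $\widetilde\cE$ by \eqref{eq:tilting}, using these lifts.

1) The thick subcategories $\cA_d$ generated by the $\widetilde\cE_d$ form a semi-orthogonal decomposition
$$\Perf(X_{\bS})=\la\cA_{k(n-k)},\dots,\cA_0\ra,\qquad
\cA_d\otimes\Z\simeq D^b(\Rep(\Z,GL_k)^d_{[0,n-k]}).$$

2) It has a right dual decomposition
$$\Perf(X_{\bS})=\la\cC_0,\dots,\cC_{k(n-k)}\ra,\qquad
\cC_d\otimes\Z\simeq D^b(\Rep(\Z,GL_{n-k})^d_{[0,k]}).$$

3) The four collections of Theorem \ref{th:efimov} 3) lift uniquely to full exceptional collections, which satisfy the same duality relations.

4) The object $\widetilde\cE$ generates $\Perf(X_{\bS})$. The ring spectrum $\widetilde\cB=\End(\widetilde\cE)$ is free, and $\pi_0\widetilde\cB=\cB(k,n)$. For each of the two quasi-hereditary structures, the standard and costandard modules lift uniquely to perfect $\widetilde\cB$-modules $\widetilde\Delta_a$, $\widetilde\nabla_a$. These are free as spectra, and $\Hom(\widetilde\Delta_a,\widetilde\nabla_b)$ is $\bS$ for $a=b$ and zero otherwise. The module $\widetilde\cB$ is a finite iterated extension of the unshifted modules $\widetilde\Delta_a$.
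\end{theo}

Extension of scalars gives the same statements over any $\E_\infty$-ring, and over $\Z$ it gives back Theorem \ref{th:efimov}, which is an input to our proof. For other groups we obtain the following extension of the theorem of Samokhin and van der Kallen \cite{SvdK}, who work over $\Z$.

\begin{theo}\label{th:flags}
For every flag scheme $X$, with the $\E_1$-form constructed below, $\Perf(X_{\bS})$ has a full exceptional collection. Moreover, every full exceptional collection in $\Perf(X)$ lifts to one in $\Perf(X_{\bS})$, uniquely up to isomorphism.
\end{theo}

All these existence statements rest on one construction. Let $\Lambda^+$ be the monoid of dominant weights of $\bG$, and let $V(\lambda)$ be the Weyl module over $\Z$, with highest weight generator $v_\lambda$. The Cox ring of the full flag scheme is
$$\Cox=\bigoplus_{\lambda\in\Lambda^+}V(\lambda)^*.$$
Its multiplication is dual to the $\bG$-maps $V(\lambda+\lambda')\to V(\lambda)\otimes V(\lambda')$ which send $v_{\lambda+\lambda'}$ to $v_\lambda\otimes v_{\lambda'}$.

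\begin{theo}\label{th:cox}
There is a $\Lambda^+$-graded $\E_1$-ring spectrum $R$ with free components and $\pi_0R\cong\Cox$. For $\bG=SL_n$ there is an $\E_2$-ring with these properties.
\end{theo}

We do not know whether $\E_2$-forms exist for all flag schemes outside type $A$, and we make no claim about uniqueness of forms.

Here is the plan of the paper. In Section \ref{sec:factorization} we collect some facts on Borel--Moore homology and factorization spaces. In Section \ref{sec:maps} we realize $\Cox$ as the top homology of a factorization space attached to the Langlands dual group. This space also has homology in lower degrees, which cannot simply be truncated away over $\bS$. In Section \ref{sec:purity} we remove it geometrically, in two ways, and prove Theorem \ref{th:cox}. Section \ref{sec:base} deals with base change from $\bS$ to $\Z$ and proves Theorem \ref{th:forms}. Theorems \ref{th:main} and \ref{th:flags} are proved in Section \ref{sec:grass}.

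Projective spaces and toric varieties over $\bS$ are classical, since they are glued from monoid algebras; see \cite{SAG} and \cite{BH}. The recent relative decompositions of Jiang and Zong \cite{JZ} are over animated rings, hence over $\Z$. The idea of reaching representation theory over $\bS$ through Whittaker sheaves on the affine Grassmannian is due to Gaitsgory and Lurie, see \cite{Lu1}. Our potential is the one studied in \cite{BDF}, following Gaiotto and Witten. Proposition \ref{prop:top} is essentially known \cite{MV,An,BKK}, and the computations of Section \ref{sec:purity} are topological relatives of the geometric Casselman--Shalika formula \cite{FGV,NP}. The principle that sufficiently commutative lifts to $\bS$ force lifts of Frobenius is also known; compare \cite{Dev}.

\section{Borel--Moore homology and factorization spaces}\label{sec:factorization}

\subsection{Homogeneous potentials}

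Varieties in Sections \ref{sec:factorization}--\ref{sec:purity} are complex, possibly reducible, and carry the classical topology. All spaces are locally compact and semialgebraic. Coefficients are integral unless indicated, and $\ii=\sqrt{-1}$.

Call a space \emph{negligible} if its compactly supported cohomology vanishes. The same then holds with all coefficients, and for Borel--Moore homology. A product with a half-open interval is negligible. By proper base change, so is the source of a continuous map with negligible fibres. The inclusion of a closed subset with negligible complement induces isomorphisms on $H_c^*$ and $H_*^{\BM}$.

For a variety $A$ with a regular function $\varphi$, the \emph{potential}, put
$$A_+=\{\re\varphi\geq0\}\subset A.$$
We call $\varphi$ \emph{homogeneous} if $\varphi(a\cdot x)=a\varphi(x)$ for some action of $\C^*$ on $A$.

\begin{lemma}\label{lem:potential}
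Let $\varphi$ be homogeneous, $\dim A\leq d$, and let $\F$ be a field.

1) The groups $H^{\BM}_{2d}(A_+)$ and $H_c^{2d}(A_+,\F)$ have bases indexed by the $d$-dimensional irreducible components of $A$ on which $\varphi$ vanishes.

2) The number $\chi_c(A_+)$ does not change if $A$ is replaced by the fixed locus of a second $\C^*$-action which commutes with the first and preserves $\varphi$.

3) If $A$ is smooth and affine of pure dimension $d$, then $H^i_c(A_+,\F)=0$ for $i<d$.

4) Suppose that $\varphi=\varphi_1+\varphi_2$, and that an action of $(\C^*)^2$ multiplies $\varphi_1$ and $\varphi_2$ by the two coordinates. Then $\{\re\varphi_1\geq0,\ \re\varphi_2\geq0\}$ has negligible complement in $A_+$.
\end{lemma}

\begin{proof}
Put $A_t=\varphi^{-1}(t)$. We have $A\setminus A_0\cong A_1\times\C^*$. Hence $\dim A_1\leq d-1$ and $A_+\setminus A_0\cong A_1\times\R\times[0,1]$. The last space has no $H_c^i$ or $H_i^{\BM}$ for $i\geq2d$, which gives 1). We also get $\chi_c(A_+)=\chi(A_0)-\chi(A_1)$, which gives 2).

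In 3), the variety $A_1$ is smooth and affine, and $A\setminus A_+\cong A_1\times\R^2$. By the Andreotti--Frankel theorem and Poincar\'e duality, $H_c^i(A,\F)$ and $H_c^{i+1}(A\setminus A_+,\F)$ vanish for $i<d$. The claim follows from the long exact sequence.

In 4), the complement consists of two disjoint open pieces, given by $\re\varphi_1<0$ and by $\re\varphi_2<0$. Rescaling $\varphi_1$ identifies the first with $\{\re\varphi_1<0,\ \re\varphi=0\}\times(0,1]$. The second is treated in the same way.
\end{proof}

\subsection{Factorization spaces}

Let $\Gamma$ be a finitely generated free commutative monoid. For $\gamma\in\Gamma$ let $\Conf_\gamma$ be the variety of divisors $\sum\gamma_x[x]$ on $\C$ with $\gamma_x\in\Gamma$ and $\sum\gamma_x=\gamma$. It is a product of symmetric powers of $\C$, stratified by the multiset of nonzero $\gamma_x$.

\begin{defi}
A factorization space with potential is a family of varieties $\pi\colon Y_\gamma\to\Conf_\gamma$ with regular functions $\varphi$, where $Y_0$ is a point, together with the following data.

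(i) Over the variety of pairs of disjoint divisors, isomorphisms $(y,y')\mapsto y\sqcup y'$ from $Y_\gamma\times Y_{\gamma'}$ to the pullback of $Y_{\gamma+\gamma'}$. They are associative, commutative and unital, and $\varphi(y\sqcup y')=\varphi(y)+\varphi(y')$.

(ii) An action of the group of maps $z\mapsto az+b$, compatible with $\pi$ and $\sqcup$, which multiplies $\varphi$ by $a$.
\end{defi}

Let $Y^0_\gamma$ be the fibre over $\gamma[0]$. The potential is homogeneous on it. Along any path in a stratum of type $(\gamma_1,\dots,\gamma_r)$, the family $(Y,\varphi)$ is trivial, with fibre $\prod Y^0_{\gamma_i}$ and with the sum of the potentials. This gives the following.

\begin{lemma}\label{lem:intervals}
Suppose that a locally closed subset $C\subset\Conf_\gamma$ is homeomorphic to $C'\times(0,1]$, with each interval contained in one stratum. Then $\pi^{-1}(C)\cap Y_{\gamma,+}$ is negligible.\qed
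\end{lemma}

Put $H(Y)=\bigoplus_\gamma H_*^{\BM}(Y^0_{\gamma,+})$. For $c>0$, let $I$ be the pullback of $Y_{\gamma+\gamma',+}$ to the path $\gamma[0]+\gamma'[\ii s]$, $0\leq s\leq c$. Its two ends give closed embeddings
$$Y^0_{\gamma,+}\times Y^0_{\gamma',+}\hookrightarrow I\hookleftarrow Y^0_{\gamma+\gamma',+},$$
and the second has negligible complement. This defines the \emph{fusion product} on $H(Y)$, which does not depend on $c$. It is preserved by pushforward from closed factorization subspaces and by restriction to open ones.

\begin{lemma}\label{lem:discs}
There is a $\Gamma$-graded $\E_2$-ring with finite components whose homology ring is $H(Y)$.
\end{lemma}

\begin{proof}
Let $Y_\gamma(D)$ be the part of $Y_{\gamma,+}$ lying over the divisors supported in the closed unit disc $D$. By radial scaling and Lemma \ref{lem:intervals}, it has the same Borel--Moore homology as $Y^0_{\gamma,+}$.

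Let $\mathcal D(r)$ be the space of $r$-tuples of maps $z\mapsto a_jz+b_j$, $a_j>0$, which embed $D$ into itself with disjoint images. These spaces form an $\E_2$-operad. Applying the $r$ maps and then $\sqcup$ preserves the condition $\re\varphi\geq0$, since $a_j>0$. We obtain an action of the operad. The maps
$$\mathcal D(r)\times\prod_jY_{\gamma_j}(D)\to\mathcal D(r)\times Y_{\sum\gamma_j}(D)$$
are closed embeddings. Hence the action extends to the one-point compactifications, with smash products in place of products. Take suspension spectra. To identify the product in homology, use two small discs centred at $0$ and at $\ii/2$.
\end{proof}

\section{Rational maps and the Cox ring}\label{sec:maps}

\subsection{The affine Grassmannian}

Let $G$ be the complex adjoint group dual to $\bG$. Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$, with simple roots $\alpha_i$. For $u\in U$ let $u_i$ be its simple root coordinates. The weights of $\bG$ are the coweights of $G$. Let $\rho$ be the sum of the fundamental coweights, and let $\Theta$ be the monoid generated by the simple coroots. For $\theta\in\Theta$ we write $|\theta|$ for its height.

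Put $O=\C[[z]]$ and $K=\C((z))$. In $\Gr_G=G(K)/G(O)$ consider the orbits
$$\Gr^\lambda=G(O)z^\lambda,\qquad S^\mu=U(K)z^\mu,\qquad S_-^\mu=U^-(K)z^\mu.$$
We use the following results of Mirkovi\'c and Vilonen \cite[\S\S3--6, 12, 13]{MV}, taking the weight functors with respect to $B^-$.

\smallskip
(MV1) We have $\overline{S^\mu}=\bigcup_{\nu\leq\mu}S^\nu$. For $\lambda\in\Lambda^+$ we have $S^\lambda\cap\overline{\Gr^\lambda}=U(O)z^\lambda$. All components of $\Gr^\lambda\cap S_-^{\lambda-\theta}$ and of $S^\lambda\cap S_-^{\lambda-\theta}$ have dimension $|\theta|$.

(MV2) The $G(O)$-equivariant perverse sheaves over $\Z$, with convolution, are equivalent to the representations of $\bG$. The $\nu$-weight space of a sheaf is $H_c^*(S_-^\nu,-)$, which lies in a single degree. The sheaf $\Delta_\lambda={}^pH^0(j_!\Z[\dim\Gr^\lambda])$, where $j$ is the inclusion of $\Gr^\lambda$, corresponds to $V(\lambda)$. The natural map
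$$H_c^{2|\theta|}(\Gr^\lambda\cap S_-^{\lambda-\theta})\to V(\lambda)_{\lambda-\theta}$$
is an isomorphism.

(MV3) Let $p$ be the projection to $\C$ of the Beilinson--Drinfeld Grassmannian for the two points $0$ and $x$. Let $\cG$ be the direct image of the twisted product of $\Delta_\lambda$ and $\Delta_{\lambda'}$ under the convolution map. It restricts to $\Delta_\lambda\boxtimes\Delta_{\lambda'}$ for $x\ne0$ and to $\Delta_\lambda*\Delta_{\lambda'}$ for $x=0$. For the relative version of $S_-^\nu$, the complex $Rp_!(\cG|_{S_-^\nu})$ has constant cohomology, and comparison of its stalks is the tensor structure on the weight functors.

\subsection{Two factorization spaces}

Let $Z^\theta$ be the variety of elements $f\in U(\C(z))$ with $f(\infty)=1$ such that the induced map $\mathbb P^1\to B^-\backslash G$ has degree $\theta$. This is the open zastava space. It is smooth and affine, of dimension $2|\theta|$; see \cite{FM} and \cite[\S1]{BDF}.

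At each $x\in\C$ the class of $f$ in the local affine Grassmannian lies in $S^0\cap S_-^{-\theta_x}$ for some $\theta_x\in\Theta$. We call $\sum\theta_x[x]\in\Conf_\theta$ the divisor of poles of $f$. Taking these classes identifies $Z^\theta$ with the intersection of the two relative semi-infinite orbits in the Beilinson--Drinfeld Grassmannian over $\Conf_\theta$; see \cite{FM} and \cite[\S2]{BFGM}.

We encode $\sum\lambda_x[x]\in\Conf_\lambda$ by $P=\prod(z-x)^{\lambda_x}\in T(\C(z))$. For $\Gamma=\Lambda^+\times\Theta$ put
$$Y_{\lambda,\theta}=\Conf_\lambda\times Z^\theta,\qquad
\varphi(P,f)=\sum_{x\in\C}\sum_i\Res_x\bigl(\alpha_i(P)f_i\bigr).$$
This function is regular, being a Laurent coefficient at infinity.

The classes of $Pf$ embed $Y_{\lambda,\theta}$ in the Beilinson--Drinfeld Grassmannian over $\Conf_{\lambda,\theta}$, with fibres $\prod_x(S^{\lambda_x}\cap S_-^{\lambda_x-\theta_x})$. In these terms $\varphi$ is the sum of the local functions
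\begin{equation}\label{eq:local}
uz^{\lambda_x}\mapsto\sum_i\Res u_i,
\end{equation}
which are well defined on $S^{\lambda_x}$ because $\lambda_x$ is dominant. Thus $Y$ inherits the structure of a factorization space with potential.

Let $N\subset Y$ be the closed factorization subspace defined by $PfP^{-1}\in U(\C[z])$. The potential vanishes on $N$, and
$$N^0_{\lambda,\theta}=U(O)z^\lambda\cap S_-^{\lambda-\theta}\ \subset\
Y^0_{\lambda,\theta}=S^\lambda\cap S_-^{\lambda-\theta}.$$

\begin{prop}\label{prop:top}
The subring $H^{\mathrm{top}}(N)=\bigoplus H^{\BM}_{2|\theta|}(N^0_{\lambda,\theta})$ of $H(N)$ is isomorphic to $\Cox$. Its $(\lambda,\theta)$-component is dual to $V(\lambda)_{\lambda-\theta}$.
\end{prop}

\begin{proof}
Under the projection $\Gr^\lambda\to Gz^\lambda$, the set $U(O)z^\lambda$ is the preimage of the open cell $Uz^\lambda$. Each component of $\Gr^\lambda\cap S_-^{\lambda-\theta}$ is $B^-$-stable, so the closure of its image contains the unique $B^-$-fixed point $z^\lambda$. Hence $N^0_{\lambda,\theta}$ is open and dense in $\Gr^\lambda\cap S_-^{\lambda-\theta}$. By (MV2),
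\begin{equation}\label{eq:weyl}
H_c^{2|\theta|}(N^0_{\lambda,\theta})=V(\lambda)_{\lambda-\theta}.
\end{equation}
Let $v_\lambda$ be the class of the point $N^0_{\lambda,0}$.

In the setting of (MV3), let $\cU$ be the intersection of the support of $\cG$ with the relative orbit $S^{\lambda+\lambda'}$. It is open in this support. Its preimage under the convolution map is the twisted product of the cells $U(O)z^\lambda$ and $U(O)z^{\lambda'}$, and maps to $\cU$ properly and bijectively. So $\cG|_{\cU}$ is a shifted constant sheaf.

For $\nu=\lambda+\lambda'-\theta$, the family $\cN=\cU\cap S_-^\nu$ is the restriction of $N_{\lambda+\lambda',\theta}$ to $P=z^\lambda(z-x)^{\lambda'}$. Extension by zero maps $R^{2|\theta|}p_!\Z_{\cN}$ to the constant sheaf of (MV3). By \eqref{eq:weyl}, for $x\ne0$ this map identifies the stalk with $(V(\lambda)\otimes V(\lambda'))_\nu$. For $x=0$ it is the $\nu$-component of the morphism $\Delta_{\lambda+\lambda'}\to\Delta_\lambda*\Delta_{\lambda'}$ which is the identity on the open orbit.

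The transpose of the fusion product is the cospecialization map of $R^{2|\theta|}p_!\Z_{\cN}$. Summing over $\theta$, we see that it is a $\bG$-map $V(\lambda+\lambda')\to V(\lambda)\otimes V(\lambda')$. The case $\theta=0$ shows that it sends $v_{\lambda+\lambda'}$ to $v_\lambda\otimes v_{\lambda'}$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
For $\theta\ne0$, the potential does not vanish identically on any irreducible component of $Y^0_{0,\theta}$.
\end{lemma}

\begin{proof}
Suppose that it vanishes on a component $C$. The connected group $T(O)$ preserves $C$. As $G$ is adjoint, it multiplies the coordinates $u_i$ by arbitrary independent units of $O$. By \eqref{eq:local}, every point $uz^0\in C$ has $u_i\in O$ for all $i$.

Fix $i$, and let $U'\subset U$ be the unipotent radical of the $i$-th minimal parabolic subgroup. Then $C\subset U'(K)z^0\subset S^0$. The root subgroup $U_{-\alpha_i}$ preserves $U'(K)z^0$ and $S_-^{-\theta}$. So $U_{-\alpha_i}C$ is an irreducible subset of $Y^0_{0,\theta}$, and it must equal $C$.

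It follows that $C$ is $B^-$-stable, so $UB^-C\subset S^0$. Since $UB^-$ is dense in $G$, we get $G\overline C\subset\overline{S^0}$. The $T$-action shows that $z^{-\theta}\in\overline C$. By (MV1), $w\theta\geq0$ for every $w$ in the Weyl group. The sum of the elements $w\theta$ is zero, so $\theta=0$.
\end{proof}

\section{Lifting the Cox ring}\label{sec:purity}

\subsection{Arbitrary type}

We enlarge $N^0_{\lambda,\theta}$ by allowing the poles of $f$ to escape along a ray. Put
$$A_{\lambda,\theta}=\{(z^\lambda,f)\in Y_{\lambda,\theta,+}\mid\text{all poles of $f$ lie in }[0,\infty)\}.$$

\begin{prop}\label{prop:purity}
The Borel--Moore homology of $A_{\lambda,\theta}$ is concentrated in degree $2|\theta|$. In this degree the closed embedding $N^0_{\lambda,\theta}\subset A_{\lambda,\theta}$ induces an isomorphism.
\end{prop}

\begin{proof}
Write $A=A_{\lambda,\theta}$. All the groups are finitely generated, so it is enough to prove the corresponding statements for $H_c^*$ with coefficients in an arbitrary field.

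\smallskip
\emph{Step 1: vanishing above degree $2|\theta|$.} Filter $A$ by the number $r$ of distinct nonzero poles. The strata are
\begin{equation}\label{eq:strata}
\R^r\times\bigl(Y^0_{\lambda,\theta_0}\times Y^0_{0,\theta_1}\times\dots\times Y^0_{0,\theta_r}\bigr)_+,
\qquad \sum_j\theta_j=\theta,\quad\theta_1,\dots,\theta_r\ne0.
\end{equation}
By Lemma \ref{lem:potential} 4), we may impose the condition $\re\varphi\geq0$ on each factor separately without changing $H_c^*$. By Lemma \ref{lem:potential} 1) and Lemma \ref{lem:nonzero}, the factor with index $j\geq1$ has cohomology in degrees at most $2|\theta_j|-1$. Hence each stratum has cohomology in degrees at most $2|\theta|$.

The space $Y^0_{\lambda,\theta,+}\setminus N^0_{\lambda,\theta}$ has real dimension at most $2|\theta|$. So the same bound holds for $A\setminus N^0_{\lambda,\theta}$, and the restriction
\begin{equation}\label{eq:restriction}
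H_c^{2|\theta|}(A)\to H_c^{2|\theta|}(N^0_{\lambda,\theta})
\end{equation}
is surjective.

\smallskip
\emph{Step 2: vanishing below degree $2|\theta|$.} Regard $\varphi=\varphi(z^\lambda,-)$ as a function on $Z^\theta$, and put $\sigma(f)=\sum_x|\theta_x|\,x$. The dilation $f(z)\mapsto a^{-\lambda}f(z/a)a^\lambda$ multiplies both $\varphi$ and $\sigma$ by $a$. Conjugation by $b^\rho$ multiplies $\varphi$ by $b$ and preserves $\sigma$. Apply Lemma \ref{lem:potential} 3) and 4) to the potential $\varphi+\sigma$. We find that
$$A'=\{\re\varphi\geq0,\ \re\sigma\geq0\}\subset Z^\theta$$
has no cohomology below degree $2|\theta|$. It remains to show that $A'\setminus A$ is negligible.

Filter the set of divisors with $\re\sigma\geq0$ by the number of non-real points, counted with multiplicity. Where this number is fixed and positive, translate all the non-real points simultaneously to the right. This identifies the piece with the product of $[0,\infty)$ and its subset $\{\re\sigma=0\}$.

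Next filter the real divisors by the number of negative points. Where this number is fixed and positive, multiply all the negative points by $s\in(0,1]$. This identifies the piece with the product of $(0,1]$ and its subset $\{\sigma=0\}$.

Neither motion changes the coincidences among the poles and the point $0$. Thus Lemma \ref{lem:intervals} applies to all these pieces. The remaining divisors are exactly those supported in $[0,\infty)$.

\smallskip
\emph{Step 3: the Euler characteristic.} Put $\kappa=\lambda+\rho$ and
$$\chi_\lambda=\sum_\theta\chi_c(Y^0_{\lambda,\theta,+})\,e^{-\theta}.$$
The action $f(z)\mapsto a^{-\kappa}f(z/a)a^\kappa$ on the varieties $Y^0_{\lambda,\theta}$ preserves $\varphi$. Its fixed points are the elements $f=z^{-\kappa}uz^\kappa$ with $u\in U$, and on them $\varphi=\sum u_i$. The point $z^\kappa$ is fixed by $B^-$. So if $u\in B^-wB^-$, then $uz^\kappa\in S_-^{w\kappa}$, which means that $\theta=\kappa-w\kappa$. By Lemma \ref{lem:potential} 2),
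$$\chi_\lambda=\sum_w\varepsilon(w)\,e^{w\kappa-\kappa},\qquad
\varepsilon(w)=\chi_c\bigl((U\cap B^-wB^-)_+\bigr).$$

The set $U\cap(B^-wB^-\sqcup B^-ws_iB^-)$ is stable under right multiplication by $U_{\alpha_i}\cong\C$, which translates $\varphi$. Its part $\re\varphi\geq0$ is therefore a product with a closed half-plane, and $\varepsilon(w)+\varepsilon(ws_i)=0$. Since $\varepsilon(1)=1$, the function $\varepsilon$ is the sign character.

By \eqref{eq:strata} and the Weyl character formula,
$$\sum_\theta\chi_c(A_{\lambda,\theta})\,e^{-\theta}
=\chi_\lambda\sum_{r\geq0}(-1)^r(\chi_0-1)^r
=\frac{\chi_\lambda}{\chi_0}=e^{-\lambda}\operatorname{ch}V(\lambda).$$
By Steps 1 and 2, the dimension of the source of \eqref{eq:restriction} is thus the rank of $V(\lambda)_{\lambda-\theta}$. By \eqref{eq:weyl} the same is true of the target. Hence \eqref{eq:restriction} is an isomorphism.
\end{proof}

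We now thicken the rays, so that they can be stacked. Put $\deg\lambda=\sum_i\la\alpha_i,\lambda\ra$ and
$$J_\lambda=\{\ii s\mid0\leq s\leq\deg\lambda-1\},$$
so that $J_0$ is empty. Let $M_{\lambda,\theta}\subset Y_{\lambda,\theta,+}$ consist of the pairs $(P,f)$ such that the divisor of $P$ is supported in $J_\lambda$ and the poles of $f$ lie in $J_\lambda+[0,\infty)$. Let $\tau_\lambda$ be translation by $\ii\deg\lambda$. The formula
$$y\cdot y'=y\sqcup\tau_\lambda(y')$$
defines closed embeddings $M_{\lambda,\theta}\times M_{\lambda',\theta'}\to M_{\lambda+\lambda',\theta+\theta'}$, because the two half-strips are closed and disjoint. These maps are strictly associative, and the point $M_{0,0}$ is a unit.

\begin{theo}\label{th:monoid}
The Borel--Moore homology ring of the monoid $M$ is $\Cox$. The homology of $M_{\lambda,\theta}$ lies in degree $2|\theta|$.
\end{theo}

\begin{proof}
The complement of $A_{\lambda,\theta}$ in $M_{\lambda,\theta}$, for $\lambda\ne0$, lies over the divisors which have a non-real point. Multiplying all imaginary parts by $s\in(0,1]$ preserves the strata. It identifies this set of divisors with the product of $(0,1]$ and the subset where the largest imaginary part is $\deg\lambda-1$. By Lemma \ref{lem:intervals} the complement is negligible.

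Proposition \ref{prop:purity} now shows that $H^{\mathrm{top}}(N)\to\bigoplus H^{\BM}_*(M_{\lambda,\theta})$ is bijective; the case $\lambda=0$ is trivial. Let $\gamma=(\lambda,\theta)$ and $\gamma'=(\lambda',\theta')$, with $\lambda,\lambda'\ne0$. The restriction of $N$ to the path $\gamma[0]+\gamma'[\ii s]$, $0\leq s\leq\deg\lambda$, is contained in $M_{\gamma+\gamma'}$. Hence the bijection takes the fusion product to the product of $M$. Apply Proposition \ref{prop:top}.
\end{proof}

\subsection{Type $A$}

The rays use up one of the two directions of the plane. In type $A$ we can do without them, by using Laumon's spaces of quasiflags \cite{Lau}.

Let $G=PGL_n$, and lift the fundamental coweights to $(1,\dots,1,0,\dots,0)\in\Z^n$. For $0\leq i<n$ let $F_i\subset K^n$ be spanned by $e_{i+1},\dots,e_n$. Consider chains
\begin{equation}\label{eq:chain}
L_0\supset L_1\supset\dots\supset L_{n-1},\qquad L_i\text{ an $O$-lattice in }F_i,\quad L_0\in S^\lambda.
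\end{equation}
Each $L_i$ is spanned by the columns of an upper triangular matrix with diagonal entries $z^{\mu_{i,i+1}},\dots,z^{\mu_{i,n}}$. The exponents depend only on $L_i$, and $\mu_{0,j}=\lambda_j$. The inclusions imply that
$$m_{ij}:=\mu_{i,j}-\mu_{i-1,j}\geq0\qquad(1\leq i<j\leq n).$$
Define the degree of the chain to be $\theta=\sum m_{ij}(e_i-e_j)$. For given $\lambda$, fixing $\theta$ is the same as fixing the determinants of all the $L_i$.

The same conditions in the Beilinson--Drinfeld Grassmannian of $GL_n\times\dots\times GL_1$ define a variety $Q_{\lambda,\theta}$ over $\Conf_{\lambda,\theta}$. Translation by $P$ identifies it with the product of $\Conf_\lambda$ and the based Laumon space of degree $\theta$. With the potential \eqref{eq:local}, applied to $L_0$, it is a factorization space with potential. The open subspace where all the $L_i$ are saturated in $L_0$ is $Y$.

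\begin{theo}\label{th:laumon}
We have $H(Q)\cong\Cox$, and the homology of $Q^0_{\lambda,\theta,+}$ lies in degree $2|\theta|$.
\end{theo}

\begin{proof}
Stratify $Q^0_{\lambda,\theta}$ by the array $(\mu_{i,j})$. On a stratum, we construct basis matrices $g_i$ of the $L_i$ by descending induction, starting from $g_{n-1}=z^{\mu_{n-1,n}}$.

Given $g_i$, put $g'=\operatorname{diag}(z^{\mu_{i-1,i}},g_i)$. The possible lattices $L_{i-1}$ have bases $g_{i-1}=g'(h^{(i)})^{-1}$. Here $h^{(i)}$ is an upper triangular matrix over $O$, indexed by $i,\dots,n$, with diagonal $1,z^{m_{i,i+1}},\dots,z^{m_{in}}$. It is determined up to left multiplication by a unitriangular matrix over $O$. Its unique normal form has polynomials of degree less than $m_{ij}$ above the diagonal in column $j$. So the stratum is an affine space of dimension $\sum(j-i)m_{ij}=|\theta|$.

The entries just above the diagonal are additive on $U(K)$. Hence in these coordinates
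$$\varphi=-\sum_{1\leq i\leq j<n}\Res\bigl(z^{\mu_{i-1,j}-\mu_{i,j+1}}\,h^{(i)}_{j,j+1}\bigr).$$
This is a linear function whose terms involve different coordinates. The $(i,j)$-term is nonzero exactly when $\mu_{i,j+1}>\mu_{i-1,j}\geq\mu_{i-1,j+1}$. The row $\lambda$ is non-increasing, so induction on $i$ shows that $\varphi$ vanishes on the stratum if and only if
$$\mu_{i-1,j}\geq\mu_{i,j+1}\geq\mu_{i-1,j+1}\quad\text{for all }i,j.$$
These are the inequalities defining Gelfand--Tsetlin patterns. On every other stratum the condition $\re\varphi\geq0$ cuts out a closed half-space, which is negligible. Thus $H_*^{\BM}(Q^0_{\lambda,\theta,+})$ is free, lies in degree $2|\theta|$, and has the same rank as $V(\lambda)_{\lambda-\theta}$.

Now consider the maps
$$H^{\BM}_{2|\theta|}(Q^0_{\lambda,\theta,+})\longrightarrow
H^{\BM}_{2|\theta|}(Y^0_{\lambda,\theta,+})\longleftarrow
H^{\BM}_{2|\theta|}(N^0_{\lambda,\theta}),$$
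which respect fusion products. In the bases of Lemma \ref{lem:potential} 1), the first map is a coordinate projection and the second is a coordinate inclusion. The two outer groups have equal ranks, so both maps are isomorphisms. Apply Proposition \ref{prop:top}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cox}]
The one-point compactifications of the $M_{\lambda,\theta}$ form a graded monoid in pointed finite complexes. Their suspension spectra form a graded $\E_1$-ring $R'$. For $SL_n$, let $R'$ instead be the $\E_2$-ring attached to $Q$ by Lemma \ref{lem:discs}. In both cases $R'$ has homology ring $\Cox$, and the homology of $R'_{\lambda,\theta}$ lies in degree $2|\theta|$.

The spectra $\Sigma^{-2j}\bS$, placed in weight $j$, form a graded $\E_2$-ring whose homology is a Laurent polynomial ring \cite{Lu2}. Pull it back along $(\lambda,\theta)\mapsto|\theta|$ and tensor it componentwise with $R'$. We obtain a ring with components
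$$R_\lambda=\bigoplus_\theta\Sigma^{-2|\theta|}R'_{\lambda,\theta}.$$
Each summand is a finite spectrum whose homology is a free group in degree zero. By the Hurewicz and Whitehead theorems it is free. For given $\lambda$ only finitely many summands are nonzero. Hence $R_\lambda$ is free, and $\pi_0R=H_0(R)=\Cox$.
\end{proof}

\section{Base change from $\bS$ to $\Z$}\label{sec:base}

We will often use the following consequences of the Hurewicz theorem. A bounded below spectrum is zero, connective, finite or free as soon as its integral homology is respectively zero, connective, finitely generated, or a finitely generated free group in degree zero. A bounded below module over a connective $\E_1$-ring $C$ is perfect as soon as its base change to $\pi_0C$ is perfect \cite[\S2.7]{SAG}.

\subsection{Construction of the forms}

Let $X$ be a flag scheme. Choose $\lambda\in\Lambda^+$ corresponding to an ample line bundle $\cL$ on $X$. This bundle is globally generated, and $H^0(X,\cL^j)=V(j\lambda)^*$. From now on $R$ denotes the graded $\E_m$-ring $\bigoplus_{j\geq0}R_{j\lambda}$, where $m=2$ for $SL_n$ and $m=1$ otherwise. Put
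$$A=\pi_0R=R\otimes\Z=\bigoplus_{j\geq0}H^0(X,\cL^j).$$
Then $\pi_*R=A\otimes\pi_*\bS$, and $A$ is central in this ring. We work with $\Z$-graded right $R$-modules.

Let $f\in A$ be homogeneous of positive degree. The cones of left multiplication by $f$ on the twists $R(j)$ are compact. Their right orthogonal consists of the modules on whose homotopy $f$ acts invertibly. The localization $L_f$ onto this subcategory therefore preserves colimits. Since $f$ is central in $\pi_*R$, the module $L_fR$ is the telescope of $f$. It follows that
$$(\pi_*M)[f^{-1}]\cong\pi_*L_fM$$
for every $M$, as both sides are homology theories and the natural map is an isomorphism on the $R(j)$. In particular $L_fL_g=L_{fg}$.

For an open $\Omega\subset X$, call $M$ \emph{$\Omega$-null} if $\pi_*M$ vanishes on the preimage of $\Omega$ in $\Spec A$. Choose a finite cover $\Omega=\bigcup X_{f_i}$, and put $f_I=\prod_{i\in I}f_i$ and
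\begin{equation}\label{eq:cech}
L_\Omega M=\lim_{I\ne\emptyset}L_{f_I}M.
\end{equation}
This module is right orthogonal to the $\Omega$-null modules. The map $M\to L_\Omega M$ becomes an equivalence after applying any $L_{f_i}$. Hence $L_\Omega$ is the localization with kernel the $\Omega$-null modules. It does not depend on the cover, and it preserves colimits.

If $m=2$, graded $R$-modules form a monoidal category. The $\Omega$-null modules are stable under twists and colimits, so they form a two-sided tensor ideal, and the localizations are monoidal \cite[\S2.2.1]{HA}. The endomorphisms of a monoidal unit form an $\E_2$-ring. Thus for both values of $m$ we get a presheaf of $\E_m$-rings
$$\widetilde\cO(\Omega)=\End(L_\Omega R)=(L_\Omega R)_0.$$
By \eqref{eq:cech} it is a sheaf. Its homotopy on $X_f$ is $\cO_X(X_f)\otimes\pi_*\bS$, and the \v Cech spectral sequence gives the same formula on every affine open set. This proves Theorem \ref{th:forms} 1) and 2).

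Fix a finite cover of $X$ by sets $X_{f_i}$ with $\deg f_i=1$. All twists of $L_{f_I}R$ are isomorphic, so the image of $L_{f_I}$ is the category of $\widetilde\cO(X_{f_I})$-modules. Formula \eqref{eq:cech} identifies the image of $L_X$ with the limit $\QCoh(X_{\bS})$ of these categories. The objects $\widetilde\cO(j)=L_XR(j)$ are compact generators, and are locally free. Conversely, a locally perfect object is compact, because the limit is finite. So $\Perf(X_{\bS})$ is the thick subcategory generated by the $\widetilde\cO(j)$.

\begin{lemma}\label{lem:proper}
For $E,F\in\Perf(X_{\bS})$ the spectrum $\Hom(E,F)$ is finite, and
$$\Hom(E,F)\otimes\Z\simeq\RHom(E_{\Z},F_{\Z}).$$
If $F_{\Z}=0$, then $F=0$. Moreover, $\Perf(X_{\bS})\otimes\Z\simeq\Perf(X)$.
\end{lemma}

\begin{proof}
For the first two claims we may take $E=\widetilde\cO(i)$ and $F=\widetilde\cO(j)$. By \eqref{eq:cech}, $\Hom(E,F)$ is a finite limit of connective spectra, so it is bounded below. Its homology is computed by the \v Cech complex of $\cL^{j-i}$, and is finitely generated. If $F_{\Z}=0$, it follows that $\Hom(\widetilde\cO(i),F)=0$ for all $i$. The last claim holds because the $\cL^j$ generate $\Perf(X)$.
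\end{proof}

\subsection{Lifting exceptional and tilting objects}

\begin{prop}\label{prop:lift}
1) Suppose that $E\in\Perf(X)$ satisfies $\Ext^{>0}(E,E)=0$. Then $E$ has a lift $\widetilde E$, unique up to isomorphism. An object $F\in\Perf(X_{\bS})$ lies in the thick subcategory generated by $\widetilde E$ if and only if $F_{\Z}$ lies in the one generated by $E$.

2) The lifts of an exceptional collection $E_1,\dots,E_r$ form an exceptional collection. We have $F\in\la\widetilde E_1,\dots,\widetilde E_r\ra$ if and only if $F_{\Z}\in\la E_1,\dots,E_r\ra$.
\end{prop}

\begin{proof}
1) The graded $A$-module $M=\bigoplus_{j\in\Z}R\Gamma(X,E\otimes\cL^j)$ is homologically bounded below. We lift it successively to the rings $R\otimes\tau_{\leq s}\bS$. The map $\tau_{\leq s}\bS\to\tau_{\leq s-1}\bS$ is a square-zero extension by $\pi_s\bS[s]$ \cite[\S7.4.1]{HA}. By patching for bounded below modules \cite[\S16.2]{SAG}, the obstruction at this step lies in
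$$\Ext^{s+2}_{\mathrm{gr}\text{-}A}(M,M\otimes^{L}_{\Z}\pi_s\bS)
=H^{s+2}\bigl(\RHom(E,E)\otimes^{L}_{\Z}\pi_s\bS\bigr)=0.$$
The limit of the resulting tower is a bounded below graded $R$-module with reduction $M$. Let $\widetilde E$ be its image under $L_X$. On each $X_{f_I}$ it is bounded below with perfect reduction, hence perfect. So it is a lift of $E$.

If $\widetilde E'$ is another lift, then $\Hom(\widetilde E,\widetilde E')$ is connective with $\pi_0=\Ext^0(E,E)$, by Lemma \ref{lem:proper}. The identity of $E$ therefore lifts to a morphism. Its cone has zero reduction, and so vanishes.

Suppose that $F_{\Z}$ lies in the thick subcategory generated by $E$. The module $\Hom(\widetilde E,F)$ over the connective ring $C=\End(\widetilde E)$ is bounded below, and its reduction is perfect over $C\otimes\Z$. So it is perfect. The evaluation map $\Hom(\widetilde E,F)\otimes_C\widetilde E\to F$ is thus a map of perfect objects. It is an equivalence over $\Z$, hence an equivalence. The converse is clear.

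2) Exceptionality and semi-orthogonality follow from Lemma \ref{lem:proper}. Starting from $F$, take the cones of the evaluation maps $\Hom(\widetilde E_i,-)\otimes\widetilde E_i\to(-)$ successively for $i=r,\dots,1$. As the mapping spectra are finite, we obtain a perfect object $F'$ which is right orthogonal to all the $\widetilde E_i$, and the cone of $F\to F'$ lies in $\la\widetilde E_1,\dots,\widetilde E_r\ra$. If $F_{\Z}\in\la E_1,\dots,E_r\ra$, then $F'_{\Z}=0$, and so $F'=0$.
\end{proof}

\subsection{The obstruction to $\E_3$-forms}

\begin{proof}[Proof of Theorem \ref{th:forms} 3)]
Let $C$ be a connective $\E_3$-ring. The fundamental groupoid of its underlying space has two symmetric monoidal structures $\oplus$ and $\otimes$, and the second distributes over the first. For $x\in\pi_0C$ let $q(x)\in\pi_1C$ be the class of the symmetry $c_{x,x}$ of $x\otimes x$. Let $\eta$ be the generator of $\pi_1\bS=\Z/2$. Then $q(1)=0$, and
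$$q(xy)=x^2q(y)+y^2q(x),\qquad q(x+y)=q(x)+q(y)+\eta xy.$$
The first formula holds because $c_{xy,xy}$ is conjugate to $c_{x,x}\otimes c_{y,y}$. For the second, expand $(x\oplus y)^{\otimes2}$. On the two mixed terms the symmetry is the additive interchange composed with $c_{x,y}\oplus c_{y,x}$. Since $c_{y,x}c_{x,y}=1$, this is conjugate to the interchange of two copies of $xy$, whose class is $\eta xy$.

Now take $C=\widetilde\cO(\Omega)$ for an $\E_3$-form of $X$ and an affine open set $\Omega$. Since $\pi_1C=(\cO_X(\Omega)/2)\,\eta$, we can write $q(x)=\delta(x)\eta$ with a unique $\delta(x)\in\cO_X(\Omega)/2$. The formulas above say that
$$x\mapsto x^2+2\delta(x)$$
is a ring homomorphism $\cO_X(\Omega)\to\cO_X(\Omega)/4$. It is compatible with restriction. Hence it defines a lift to $X\otimes\Z/4$ of the Frobenius morphism of $X\otimes\F_2$.

Extending scalars, we see that $X\otimes\overline\F_2$ lifts together with its Frobenius to the Witt vectors of length two. By the theorem of Achinger, Witaszek and Zdanowicz \cite{AWZ}, a rational projective homogeneous variety with this property is a product of projective spaces.
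\end{proof}

\section{Derived categories of Grassmannians and flag varieties}\label{sec:grass}

\subsection{Exceptional collections}

\begin{proof}[Proof of Theorem \ref{th:flags} and of Theorem \ref{th:main} 3)]
By Proposition \ref{prop:lift}, a full exceptional collection lifts uniquely to a full exceptional collection. Every flag scheme has one over $\Z$, by \cite[Theorem 14.5]{SvdK}. Duality of two collections says that certain mapping spectra are $\bS$ and certain others are zero. By Lemma \ref{lem:proper} this can be checked over $\Z$.
\end{proof}

\subsection{The two decompositions}

\begin{proof}[Proof of Theorem \ref{th:main} 1) and 2)]
For $0\leq j\leq k$ the bundle $\Lambda^j\cF$ belongs to the collection $\{S_\lambda\cF\}$, so it lifts uniquely. Reduction to $\Z$ is monoidal. Hence $\widetilde\cE_d$ and $\widetilde\cE$ are the lifts of $\cE_d$ and $\cE$.

By Proposition \ref{prop:lift} 1), the category $\cA_d$ is the full preimage of the $d$-th component in Theorem \ref{th:efimov} 1). By Proposition \ref{prop:lift} 2), it is also generated by the lifts of the $S_\lambda\cF$ with $|\lambda|=d$. The $\cA_d$ are semi-orthogonal by Lemma \ref{lem:proper}, and they generate $\Perf(X_{\bS})$ by part 3). Further, $\cA_d=\Perf(\End\widetilde\cE_d)$, so $\cA_d\otimes\Z=\Perf(\End\cE_d)$ is the required category.

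Let $\cC_d$ be generated by the lifts of the $S_\mu\cQ$ with $|\mu|=d$. In the same way, these categories are the full preimages of the components in Theorem \ref{th:efimov} 2). They form a semi-orthogonal decomposition and have the stated reductions.

Finally, by Lemma \ref{lem:proper}, an object $F$ is left orthogonal to all the $\cA_e$ with $e\ne d$ if and only if $F_{\Z}$ is left orthogonal to all the $\cE_e$ with $e\ne d$. By Theorem \ref{th:efimov} 2), this means that $F\in\cC_d$. So the second decomposition is right dual to the first.
\end{proof}

\subsection{The tilting object}

\begin{proof}[Proof of Theorem \ref{th:main} 4)]
The object $\widetilde\cE$ generates by Proposition \ref{prop:lift} 1), so $\Perf(X_{\bS})\simeq\Perf(\widetilde\cB)$. By Lemma \ref{lem:proper} the homology of $\widetilde\cB$ is $\cB(k,n)$, a free group in degree zero. Hence $\widetilde\cB$ is free and $\pi_0\widetilde\cB=\cB(k,n)$.

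Fix one of the two quasi-hereditary structures. Its standard and costandard modules are free over $\Z$, and they form dual full exceptional collections \cite[\S3.1]{Ef}. Therefore they lift uniquely, the lifts are free as spectra, and $\Hom(\widetilde\Delta_a,\widetilde\nabla_b)$ is as stated.

Decompose the module $\widetilde\cB$ with respect to the collection $\{\widetilde\Delta_a\}$. We get a finite filtration with quotients $\widetilde\Delta_a\otimes V_a$, where the $V_a$ are finite spectra. Applying $\Hom(-,\widetilde\nabla_a)$ identifies the dual of $V_a$ with the underlying spectrum of $\widetilde\nabla_a$. Thus $V_a$ is free, and each quotient is a finite sum of copies of $\widetilde\Delta_a$.
\end{proof}

\begin{thebibliography}{BLVdB}

\bibitem[AWZ]{AWZ} P.~Achinger, J.~Witaszek, M.~Zdanowicz, Global Frobenius liftability I, J. Eur. Math. Soc. 23 (2021).

\bibitem[An]{An} J.~Anderson, A polytope calculus for semisimple groups, Duke Math. J. 116 (2003).

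\bibitem[BH]{BH} Q.~Bai, Y.~Hu, Toric mirror symmetry for homotopy theorists, preprint (2025).

\bibitem[BKK]{BKK} P.~Baumann, J.~Kamnitzer, A.~Knutson, The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures, Acta Math. 227 (2021).

\bibitem[BDF]{BDF} A.~Braverman, G.~Dobrovolska, M.~Finkelberg, Gaiotto--Witten superpotential and Whittaker D-modules on monopoles, Adv. Math. 300 (2016).

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, I.~Mirkovi\'c, Intersection cohomology of Drinfeld's compactifications, Selecta Math. 8 (2002).

\bibitem[BLVdB]{BLVdB} R.-O.~Buchweitz, G.~Leuschke, M.~Van den Bergh, On the derived category of Grassmannians in arbitrary characteristic, Compos. Math. 151 (2015).

\bibitem[Dev]{Dev} S.~Devalapurkar, Spherochromatism in representation theory and arithmetic geometry, Ph.D. thesis, Harvard University (2025).

\bibitem[Ef]{Ef} A.~I.~Efimov, Derived categories of Grassmannians over integers and modular representation theory, Adv. Math. 304 (2017).

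\bibitem[FM]{FM} M.~Finkelberg, I.~Mirkovi\'c, Semi-infinite flags I. Case of global curve $\mathbb P^1$, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, Whittaker patterns in the geometry of moduli spaces of bundles on curves, Ann. of Math. 153 (2001).

\bibitem[JZ]{JZ} Q.~Jiang, S.~Zong, Flag correspondences between derived Grassmannians: Clifford relations and flops, arXiv:2611.38859.

\bibitem[Kap]{Kap} M.~Kapranov, On the derived categories of coherent sheaves on some homogeneous spaces, Invent. Math. 92 (1988).

\bibitem[Lau]{Lau} G.~Laumon, Faisceaux automorphes li\'es aux s\'eries d'Eisenstein, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990).

\bibitem[Lu1]{Lu1} J.~Lurie, Moduli problems for ring spectra, Proceedings of the ICM (2010).

\bibitem[Lu2]{Lu2} J.~Lurie, Rotation invariance in algebraic $K$-theory, preprint (2015).

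\bibitem[HA]{HA} J.~Lurie, Higher Algebra (2017).

\bibitem[SAG]{SAG} J.~Lurie, Spectral Algebraic Geometry (2018).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, Ann. of Math. 166 (2007).

\bibitem[NP]{NP} B.~C.~Ng\^o, P.~Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, J. Algebraic Geom. 10 (2001).

\bibitem[SvdK]{SvdK} A.~Samokhin, W.~van der Kallen, Highest weight category structures on $\mathrm{rep}(B)$ and full exceptional collections on generalized flag varieties over $\Z$, arXiv:2407.13653.

\end{thebibliography}
\end{document}
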